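\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,microtype}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\Cs}{\mathscr{C}}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Joinings of time-changes of unipotent flows]{Classification of joinings for time-changes of unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the ergodic joinings of smooth time-changes of unipotent flows on compact quotients of simple Lie groups, assuming that the generator $U$ satisfies $\ad_U^3\neq0$ and that matrix coefficients decay sufficiently fast. In real rank at least two, both assumptions hold as soon as $\ad_U^5\neq0$. Every ergodic joining is either the product measure or comes from a common finite cover on which the two time-changes are cohomologous. This extends a theorem of Ratner (Invent.\ Math., 1987) on time-changes of horocycle flows.
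\end{abstract}

\maketitle

\section{Introduction}

Unipotent flows on homogeneous spaces are the best understood \emph{parabolic} systems, that is, systems whose nearby orbits separate at a polynomial rate. Their most striking feature is rigidity: by the work of Ratner \cite{Ra83,Ra90,Ra91}, their invariant measures, isomorphisms and joinings are all of algebraic origin. Recall that a \emph{joining} of two probability-preserving flows is an invariant measure for their product with the given marginals, and that the flows are \emph{disjoint} if the product measure is the only joining. A natural way to find out how much of this rigidity depends on homogeneity is to study smooth \emph{time-changes}, which keep the orbits and modify the speed.

The statistical properties of these flows have received much attention. Time-changes of horocycle flows are mixing by a theorem of Marcus \cite{Ma}. Forni and Ulcigrai \cite{FU} proved that they mix polynomially and have Lebesgue spectrum, and Ravotti \cite{Rav25} recently obtained mixing asymptotics. For time-changes of general unipotent flows, the spectrum was studied by Simonelli \cite{Si}, and polynomial mixing is due to Ravotti \cite{Rav}.

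As for rigidity, Ratner classified both the isomorphisms \cite{Ra86} and the joinings \cite{Ra87} of smooth time-changes of horocycle flows. Different rescalings of a non-trivial such time-change are disjoint \cite{KLU,FF}. The result on isomorphisms is now known in great generality: after work of Artigiani, Flaminio and Ravotti \cite{AFR}, Lindenstrauss and Wei \cite{LW} proved it for all unipotent flows on semisimple quotients that are not loosely Kronecker, and Nguyen and Wei \cite{NW} treated factor maps on more general quotients. These last two results hold for measurable time-changes. A classification of joinings cannot, since any two ergodic flows have measurable time-changes with a common circle factor. Whether Ratner's joining theorem holds for smooth time-changes of general unipotent flows is recorded as an open problem by Kanigowski and Lema\'nczyk \cite{KL}. The closest work we know of is by Tang \cite{Ta}, who extended \cite{DKW} to prove disjointness between certain time-changes and homogeneous flows when one of the groups is $\SO(n,1)$.

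In this paper we solve the problem for a large class of unipotent flows. The following is a special case of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:intro}
For $i=1,2$, let $G_i$ be a connected simple linear Lie group of real rank at least two, let $\Gamma_i<G_i$ be a torsion-free cocompact lattice, and let $U_i$ generate a unipotent flow on $M_i=\Gamma_i\backslash G_i$, with $\ad_{U_i}^5\neq0$. Let $\tau_i\colon M_i\to\R_{>0}$ be any smooth function of average one, and let $\rho$ be an ergodic joining of the two time-changes. If $\rho$ is not the product measure, then the two unipotent flows have a common finite cover on which $\tau_1$ and $\tau_2$ are cohomologous, and $\rho$ is the associated algebraic joining (see Definition~\ref{def:alg}).
\end{theorem}

For $\SL(n,\R)$, our result covers every nilpotent matrix $U$ of rank at least three with $U^2\neq0$. We also describe the joinings with an arbitrary ergodic flow (Theorem~\ref{thm:fibres}), and show that the rescalings of a non-trivial time-change are pairwise disjoint (Corollary~\ref{cor:disj}). We do not treat non-compact quotients, generators with $\ad_U^3=0$, or flows with non-integrable correlations.

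Ratner's method is to follow two nearby points in a fibre of the joining until one has drifted a \emph{bounded} distance ahead of the other along the flow. For horocycle flows the drift is essentially a polynomial in time, so it stays near a given value for a long while. In larger groups it also contains an ergodic integral of a transverse derivative of $\tau$, which has no such regularity; this difficulty is pointed out in \cite{Ta}. Our idea is to let the drift become \emph{large}. A fourth moment estimate gives lower bounds on ergodic integrals (Section~\ref{sec:erg}), and these show that the drift is a small power of time for a positive proportion of times (Section~\ref{sec:shear}). The polynomial mixing of \cite{Rav} then makes the two points independent. By iterating, we obtain arbitrarily many pairwise independent copies of the time-change, all joined to the other flow in the same way. Bessel's inequality allows this only for the product joining (Section~\ref{sec:fibres}).

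We are left with joinings whose fibres are finite modulo a compact group, which we study by renormalization in Section~\ref{sec:renorm}. There we follow the strategy of \cite{Ra86,AFR,LW}. In particular, we borrow from \cite{LW} the use of the opposite unipotent subgroup and of the spectral gap to obtain convergence. Since our maps are multivalued, we give a complete proof.

\section{Preliminaries and statement of the main result}

Functions are real-valued, $|E|$ is the Lebesgue measure of $E\subset\R$, and $A\ll B$ means $A=O(B)$.

\subsection{Unipotent flows and their centralizers}

Throughout, $G$ is a connected non-compact simple linear Lie group with Lie algebra $\mathfrak g$, the lattice $\Gamma<G$ is cocompact and torsion-free, and $\mu$ is the Haar probability measure on $M=\Gamma\backslash G$. We write $f^g(x)=f(xg)$, and we regard elements of $\mathfrak g$ as vector fields on $M$. A nilpotent element $U\neq0$ generates the unipotent flow $h_t(x)=xu_t$, where $u_t=\exp(tU)$. We set $\bU=\{u_t\}_{t\in\R}$ and
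$$
I_tf(x)=\int_0^tf(xu_r)\diff r.
$$

The Jacobson--Morozov Theorem provides $X,V\in\mathfrak g$ with $[X,U]=U$, $[X,V]=-V$ and $[U,V]=2X$. We call $\mathfrak h$ their span. The triple defines a homomorphism $\SL(2,\R)\to G$, and we use the same symbols for the matrices
$$
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
a_T=\begin{pmatrix}T^{1/2}&0\\0&T^{-1/2}\end{pmatrix},\quad
b(q,s)=\begin{pmatrix}1+q&0\\s&(1+q)^{-1}\end{pmatrix},\quad v_s=b(0,s)
$$
and for their images. We have $a_T^{-1}u_ta_T=u_{t/T}$ and $a_T^{-1}b(q,s)a_T=b(q,sT)$, as well as
\begin{equation}\label{eq:comm}
b(q,s)\,u_{m(t)}=u_t\,b(q-st,s),\qquad\text{where } m(0)=0\text{ and } m'(t)=(1+q-st)^{-2}.
\end{equation}

Let $Z$ and $L$ be the centralizers of $U$ and of $\mathfrak h$ in $G$, with Lie algebras $\mathfrak z$ and $\mathfrak l$. Let $\mathfrak n$ be the sum of the positive eigenspaces of $\ad_X$ in $\mathfrak z$, and $N=\exp\mathfrak n$. Then $Z=L\ltimes N$. The possible choices of $X$ form the affine space $X+\mathfrak n$, and $V$ is determined by $U$ and $X$; see \cite[Chapter 3]{CM}.

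Almost every point of $M$ has trivial stabilizer in $Z$. Indeed, no $\gamma\in\Gamma\setminus\{e\}$ is central, so $\{g: g^{-1}\gamma g\in Z\}$ is a proper analytic subset of $G$.

\subsection{Decay of matrix coefficients}

Let $\pi$ be a non-trivial finite-dimensional representation of $G$. Put $\omega(g)=\max\{\|\pi(g)\|,\|\pi(g)^{-1}\|\}$, and let $d$ be the degree of the polynomial $t\mapsto\pi(u_t)$. We say that $U$ has \emph{decay rate} $\beta$ if, for some $\pi$ and some $r$,
\begin{equation}\label{eq:decay}
|\langle f_1^g,f_2\rangle|\ll\|f_1\|_{\Cs^r}\|f_2\|_{\Cs^r}\,\omega(g)^{-\beta/d}
\end{equation}
for all $g\in G$ and all smooth $f_1,f_2$ of zero average. The correlations of $h_t$ are then $O(|t|^{-\beta})$.

By the spectral gap, every $U$ has some decay rate $\beta>0$. In real rank at least two, Oh \cite[Theorem 1.1]{Oh} proved that smooth matrix coefficients on the positive Weyl chamber are $O(\prod_{\chi\in S}\chi(a)^{-1/2+\varepsilon})$, for any strongly orthogonal system $S$ of positive non-multipliable roots. Taking the highest root and $\pi=\Ad$, we obtain
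\begin{equation}\label{eq:oh}
\ad_U^j\neq0\quad\Longrightarrow\quad U\text{ has decay rate $\beta$ for every }\beta<j/2.
\end{equation}
For $\SL(n,\R)$, take instead $S=\{e_i-e_{n+1-i}\}_{i\le n/2}$ and the representation $\pi$ on the endomorphisms of $\bigwedge^{\lfloor n/2\rfloor}\R^n$. This gives every $\beta<\sum_i\lfloor n_i^2/4\rfloor$, where the $n_i$ are the sizes of the Jordan blocks of $U$. The sum is at least $3$ when $U$ has rank at least three.

By \eqref{eq:decay}, a tensor power of the representation of $\SL(2,\R)$ on zero-average functions is contained in a multiple of the regular representation. We need two standard consequences. First, H\"older vectors mix polynomially \cite{CHH,Ra87b}: there is $\gamma\in(0,1)$ such that, if $\|F_i\|_2\le1$ and $\|F_i^g-F_i\|_2\le\|g-e\|^{1/2}$ for $g$ in a fixed neighbourhood of $e$ in $\SL(2,\R)$, then
\begin{equation}\label{eq:holder}
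|\langle F_1\circ h_t,F_2\rangle-\mu(F_1)\mu(F_2)|\ll(1+|t|)^{-\gamma}.
\end{equation}
Second, the discrete free group generated by $u_2$ and $v_2$ has no almost invariant vectors of zero average. Hence, for every measurable $A\subset M$,
\begin{equation}\label{eq:expand}
\mu(A)(1-\mu(A))\ll\mu(Au_2\setminus A)+\mu(Av_2\setminus A).
\end{equation}

When $\beta>1$, we define
$$
\sigma(f_1,f_2)=\int_\R\big(\langle f_1\circ h_t,f_2\rangle-\mu(f_1)\mu(f_2)\big)\diff t,\qquad\sigma(f)^2=\sigma(f,f).
$$
If $f$ has zero average, then
\begin{equation}\label{eq:var}
\|I_Tf\|_2^2=\int_{-T}^T(T-|t|)\langle f\circ h_t,f\rangle\diff t=T\sigma(f)^2+o(T),
\end{equation}
and the error is $O(1)$ if $\beta>2$. Thus $\sigma(\cdot)$ is a seminorm, which is $Z$-invariant and $\Cs^r$-continuous. Similarly, for any interval $J$ and any family $f_t$ of zero-average functions,
\begin{equation}\label{eq:family}
\Big\|\int_Jf_t\circ h_t\diff t\Big\|_2\ll|J|^{1/2}\sup_t\|f_t\|_{\Cs^r}.
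\end{equation}

\subsection{Time-changes}

A \emph{generator} is a smooth function $\tau\colon M\to\R_{>0}$ with $\mu(\tau)=1$. We write $\Theta(x,t)=I_t\tau(x)$. The time-change $h^\tau$ is the flow of $\tau^{-1}U$, so that
$$
h^\tau_{\Theta(x,t)}(x)=xu_t.
$$
It preserves the measure $\diff\mu^\tau=\tau\diff\mu$. Two generators $\tau,\tau'$ are \emph{cohomologous} if $I_t(\tau-\tau')=w\circ h_t-w$ for a measurable function $w$. In this case, $x\mapsto h^{\tau'}_{w(x)}(x)$ is an isomorphism between the two time-changes which preserves each orbit. We will use the following result.

\begin{theorem}[Ravotti \cite{Rav}]\label{thm:rav}
For every generator $\tau$ there are $\beta'>0$ and $r$ such that, for all smooth $f_1,f_2$ and all $t\geq1$,
$$
\Big|\int_Mf_1\circ h^\tau_t\cdot f_2\diff\mu^\tau-\mu^\tau(f_1)\mu^\tau(f_2)\Big|\ll\|f_1\|_{\Cs^r}\|f_2\|_{\Cs^r}\,t^{-\beta'}.
$$
\end{theorem}

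\begin{definition}\label{def:adm}
The time-change $h^\tau$ is \emph{admissible} if $\ad_U^3\neq0$ and one of the following holds:
\begin{itemize}
\item[(i)] $U$ has decay rate $\beta>2$;
\item[(ii)] $U$ has decay rate $\beta>1$, and $\sigma(Y\tau)>0$ for all $Y\in\mathfrak z\setminus\R U$.
\end{itemize}
An admissible time-change is \emph{reduced} if, for some choice of the triple $U,X,V$, there is a compact subgroup $K<L$, with Lie algebra $\mathfrak k$, such that $\tau$ is $K$-invariant and $\sigma(Y\tau)>0$ for all $Y\in\mathfrak z\setminus(\R U\oplus\mathfrak k)$.
\end{definition}

Condition (i) puts no restriction on $\tau$. We will see in Lemma~\ref{lem:reduce} that an admissible generator is cohomologous to $1$ if $\sigma(\tau)=0$, and to a reduced one otherwise.

The second case is open and dense, because $\sigma(f)>0$ for every non-constant $\SO(2)$-invariant $f$. To see this, assume that $\mu(f)=0$ and write $\langle f^g,f\rangle=\Phi(\operatorname{tr}g^{\top}g)$ for $g\in\SL(2,\R)$. If $\sigma(f)=0$, then $\sigma(f^{a_T},f)=0$ for all $T$, that is, $\int_\R\Phi(\xi+t^2)\diff t=0$ for all $\xi\geq2$. Now $\Phi\in L^p$ for some $p<2$, and the Abel transform is injective on this space, so $f=0$.

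\subsection{The main result}

Consider two sets of data $(G_i,M_i,U_i,\tau_i)$, $i=1,2$, as above. A \emph{correspondence} is a closed orbit $M'\subset M_1\times M_2$ of a connected subgroup of $G_1\times G_2$ whose Lie algebra is the graph of an isomorphism $\mathfrak g_1\to\mathfrak g_2$ sending $U_1$ to $U_2$. It is a finite cover of both $M_1$ and $M_2$, and the flow $(y,x)\mapsto(yu_t,xu_t)$ is ergodic for its Haar measure $\mu'$.

By Ratner's theorem \cite{Ra91}, every orbit of this flow on $M_1\times M_2$ equidistributes in a closed orbit of a connected subgroup. A subalgebra of $\mathfrak g_1\oplus\mathfrak g_2$ which projects onto both factors is either the whole algebra or a graph. Therefore:
\begin{itemize}
\item[(R)] \emph{If $y\in M_1$ and $x\in M_2$ have dense orbits, then either $(yu_t,xu_t)$ equidistributes towards $\mu_1\times\mu_2$, or $(y,x)$ lies in a correspondence.}
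\end{itemize}

\begin{definition}\label{def:alg}
A joining of $h^{\tau_1}$ and $h^{\tau_2}$ is \emph{algebraic} if there are a correspondence $M'$ and a measurable function $w\colon M'\to\R$ satisfying, for every $t$ and $\mu'$-almost everywhere,
\begin{equation}\label{eq:cohom}
\Theta_1(y,t)-\Theta_2(x,t)=w(yu_t,xu_t)-w(y,x),
\end{equation}
such that the joining is the image of $\tau_1(y)\diff\mu'(y,x)$ under $(y,x)\mapsto\big(y,h^{\tau_2}_{w(y,x)}(x)\big)$.
\end{definition}

Our main result is the following. By \eqref{eq:oh}, it contains Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
Assume that $h^{\tau_1}$ and $h^{\tau_2}$ are both admissible, or that $h^{\tau_2}$ is admissible and $\sigma(\tau_2)>0$. Then every ergodic joining of $h^{\tau_1}$ and $h^{\tau_2}$ is either the product measure or algebraic.
\end{theorem}

The first half of the proof does not use the structure of one of the two flows.

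\begin{theorem}\label{thm:fibres}
Let $h^\tau$ be a reduced time-change, with compact group $K$, and let $S$ be an ergodic flow on a standard probability space $(\mathcal Y,\nu)$. Let $\rho=\int\delta_y\times\rho_y\diff\nu(y)$ be an ergodic joining of $S$ and $h^\tau$ other than $\nu\times\mu^\tau$. Then there is $n\geq1$ such that almost every $\rho_y$ is carried by $n$ orbits of $K$, each of mass $1/n$.
\end{theorem}

In particular, if $K$ is trivial, then $h^\tau$ is a finite extension of each of its non-trivial factors. We also obtain a numerical criterion for disjointness.

\begin{corollary}\label{cor:disj}
Two admissible time-changes with $\sigma(\tau_1)\neq\sigma(\tau_2)$ are disjoint. If $h^\tau$ is admissible and $\tau$ is not cohomologous to $1$, then the flows $\{h^\tau_{pt}\}_{t\in\R}$, $p>0$, are pairwise disjoint.
\end{corollary}

\section{Estimates on ergodic integrals}\label{sec:erg}

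\subsection{Upper bounds and the variance}

As in \cite[\S3]{Rav}, we deduce pointwise upper bounds from $L^2$-estimates. We use the Rademacher--Menshov argument in order to keep the exponent.

\begin{lemma}\label{lem:upper}
Let $\phi_t$ be a smooth flow on a compact manifold, preserving a smooth probability volume $\lambda$. Assume that $|\langle f\circ\phi_t,f\rangle|\ll\|f\|_{\Cs^r}^2(1+|t|)^{-\beta}$ when $\lambda(f)=0$, and let $\theta>\max\{1/2,1-\beta/2\}$. There are an integer $r'$ and an almost everywhere finite measurable function $R$ such that, for all smooth $f$ and all $t\in\R$,
$$
\Big|\int_0^tf(\phi_sx)\diff s-t\lambda(f)\Big|\le R(x)\|f\|_{\Cs^{r'}}(1+|t|)^\theta .
$$
\end{lemma}

\begin{proof}
Fix $\theta'$ with $\max\{1/2,1-\beta/2\}<\theta'<\theta$, and let $\lambda(f)=0$. The integral of $f\circ\phi_s$ over an interval of length $2^j$ has $L^2$-norm $O(\|f\|_{\Cs^r}2^{j\theta'})$. For $|t|\le2^n$, the interval between $0$ and $t$ is a union of dyadic intervals of distinct lengths, up to a piece of length at most one. Hence the supremum of the ergodic integrals over $|t|\le2^n$ has $L^2$-norm
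$$
\ll\|f\|_{\Cs^r}\sum_{j=0}^n2^{(n-j)/2}2^{j\theta'}\ll\|f\|_{\Cs^r}2^{n\theta'}.
$$
It follows that $R_f=\sup_t(1+|t|)^{-\theta}|\int_0^tf\circ\phi_s\diff s|$ satisfies $\|R_f\|_2\ll\|f\|_{\Cs^r}$. Let $e_j$ be the non-constant Laplace eigenfunctions of a metric with volume $\lambda$. We have $\|e_j\|_{\Cs^r}\ll j^A$ for some $A$, and $|\langle f,e_j\rangle|\ll j^{-A-2}\|f\|_{\Cs^{r'}}$ for some $r'$. We take for $R$ a multiple of $\sum_jj^{-A-2}R_{e_j}$.
\end{proof}

The lemma applies to $h_t$, and by Theorem~\ref{thm:rav} to $h^\tau_t$. It also applies to $h^\tau_t\times h^\tau_t$, as one sees by expanding a function on $M\times M$ in products of eigenfunctions.

\begin{lemma}\label{lem:c0}
If $U$ has decay rate $\beta>1$, then $\sigma(f_1^z,f_2)\to0$ as $z\to\infty$ in $Z/\bU$.
\end{lemma}

\begin{proof}
Let $P$ be the leading coefficient of $\pi(u_t)$. The polynomials $\pi(zu_t)^{\pm1}$ have leading coefficients $\pi(z)^{\pm1}P$, up to sign. The map $\pi(z)$ preserves the image of $P$, and either it or its inverse has spectral radius at least one there. So one of these two coefficients is bounded away from zero, uniformly in $z$, and therefore $|\{t:\omega(zu_t)\le Q\}|\ll Q^{1/d}$. Summing over dyadic values of $Q$, we get
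$$
\int_\R\omega(zu_t)^{-\beta/d}\diff t\ll\big(\min_t\omega(zu_t)\big)^{(1-\beta)/d}.
$$
Since $\omega$ is proper, the claim follows from \eqref{eq:decay}.
\end{proof}

\begin{lemma}\label{lem:reduce}
Let $h^\tau$ be admissible. If $\sigma(\tau)=0$, then $\tau$ is cohomologous to $1$. Otherwise, $\tau$ is cohomologous to the generator of a reduced time-change.
\end{lemma}

\begin{proof}
Since $\sigma$ is continuous and $Z$-invariant, $\sigma(f)=0$ implies $\sigma(Yf)=0$ for all $Y\in\mathfrak z$. In case (ii) we have $\mathfrak z\neq\R U$, so $\sigma(\tau)>0$, and $h^\tau$ is reduced with $K=\{e\}$.

Assume now that $\beta>2$. If $\mu(f)=0$ and $\sigma(f)=0$, then $I_Tf$ is bounded in $L^2$ by \eqref{eq:var}, so $f$ is an $L^2$-coboundary. This settles the case $\sigma(\tau)=0$.

Let $\sigma(\tau)>0$, and consider the closed subgroup $\Sigma=\{z\in Z:\sigma(\tau^z-\tau)=0\}$. It contains $\bU$, and its Lie algebra is $\{Y\in\mathfrak z:\sigma(Y\tau)=0\}$. On $\Sigma$ we have $\sigma(\tau^z,\tau)=\sigma(\tau)^2$, so $\Sigma/\bU$ is compact by Lemma~\ref{lem:c0}. An extension of a compact group by $\R$ splits, hence the identity component of $\Sigma$ is $\bU\times K$ with $K$ compact. The group $K$ fixes a point of the affine space $X+\mathfrak n$, so we can choose the triple with $K<L$. The generator $\tau'=\int_K\tau^k\diff k$ satisfies $\sigma(\tau-\tau')=0$. Hence it is cohomologous to $\tau$, and $\sigma(Y\tau')=\sigma(Y\tau)$ for all $Y\in\mathfrak z$.
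\end{proof}

\subsection{Lower bounds}

For the rest of this section, we assume that $\ad_U^3\neq0$ and that $U$ has decay rate $\beta>1$. Our main estimate says that, along a typical orbit, a definite proportion of the ergodic integrals of length $\ell$ have size at least $\sqrt\ell$.

\begin{proposition}\label{prop:lower}
Let $\mathcal F$ be a finite-dimensional space of smooth zero-average functions on which $\sigma$ is a norm, and let $0<\zeta<1$. There is $c>0$ such that the following holds for almost every $x$. If $T$ is a sufficiently large power of $2$ and $\ell=T^{1-\zeta}$, then, for every polynomial $p\colon[0,1]\to\mathcal F$ of degree at most $\dim G$,
$$
\Big|\Big\{t\in[0,T]:\big|I_\ell\big(p(t/T)\big)(xu_t)\big|\geq c\|p\|\sqrt\ell\Big\}\Big|\geq cT,\qquad\text{where }\|p\|=\max_s\sigma(p(s)).
$$
\end{proposition}

The asymptotics \eqref{eq:var} do not suffice for this, since the $L^2$-norm could be carried by a set of very small measure. We exclude that possibility with a fourth moment bound. As in the proofs of multiple mixing \cite{BEG}, we use a direction in $\mathfrak g$ which mostly moves one of the points involved. The assumption $\ad_U^3\neq0$ lets us prescribe such a direction at four times at once.

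\begin{lemma}\label{lem:fourth}
For every smooth $f$ of zero average, the functions $(I_Tf)^2/T$, $T\geq1$, are uniformly integrable.
\end{lemma}

\begin{proof}
The $\mathfrak h$-module $\mathfrak g$ has an irreducible submodule of dimension at least four. In it we choose $Y_0,\dots,Y_3$, with $Y_0\in\mathfrak n\setminus\R U$ of highest weight and $[U,Y_j]=Y_{j-1}$. Fix $j_0$ with $\ad_{Y_0}^{j_0+1}=0$. Commuting derivatives, we see that every element of $\mathfrak g$ maps $Y_0^n\Cs^\infty(M)$ into $Y_0^{n-j_0}\Cs^\infty(M)$. Let $n_0=3(j_0+1)$. We claim that
\begin{equation}\label{eq:fourth}
\|I_Tf\|_4^4\ll_fT^2\qquad\text{for all }f\in Y_0^{n_0}\Cs^\infty(M).
\end{equation}

Given $t_1,\dots,t_4$, write $\Lambda(f_1,\dots,f_4)=\int_M\prod_if_i(xu_{t_i})\diff\mu$. For a real polynomial $p$ of degree at most three, the curve $Y(t)=\sum_{j=0}^3(-1)^jp^{(j)}(t)Y_j$ satisfies $Y'=-[U,Y]$, so $Y(t)=\Ad(u_{-t})Y(0)$. Since $\mu$ is invariant under the flow of $Y(0)$,
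\begin{equation}\label{eq:ward}
\sum_{i=1}^4\Lambda\big(f_1,\dots,Y(t_i)f_i,\dots,f_4\big)=0 .
\end{equation}

Let $D=\max_i\min_{j\neq i}|t_i-t_j|$, and suppose that $D\geq1$. Relabel the times so that the distances $r_j=|t_1-t_j|$ satisfy $D=r_2\le r_3\le r_4$. The time $t_4$ is within $D$ of one of the others, so $r_4\le r_3+D\le2r_3$. We choose
$$
p(t)=\prod_{j=2}^4\frac{t-t_j}{t_1-t_j},\qquad\text{for which}\qquad|p^{(j)}(t_i)|\ll\frac{r_4^2}{Dr_3r_4}\ll\frac1D\quad\text{for all $i$ and all }j\geq1.
$$
As $p(t_1)=1$ and $p$ vanishes at the other three times, \eqref{eq:ward} expresses $\Lambda(Y_0f_1,f_2,f_3,f_4)$ as a combination of the terms $\Lambda(f_1,\dots,Y_jf_i,\dots,f_4)$ with coefficients $O(1/D)$. By the choice of $n_0$ we can apply this three times, and we obtain $|\Lambda(f,f,f,f)|\ll_f(1+D)^{-3}$.

If $D\le2^j$, the four times form at most two clusters of diameter $O(2^j)$. The set of such quadruples in $[0,T]^4$ thus has measure $O(T^22^{2j})$. Summing over $j$ proves \eqref{eq:fourth}.

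For a general $f$, let $A_Qf=\frac1Q\int_0^Qf^{\exp(sY_0)}\diff s$. Since $\exp(sY_0)\to\infty$ in $Z/\bU$, Lemma~\ref{lem:c0} gives $\sigma(A_Qf)\to0$ as $Q\to\infty$. The function $f_Q=(1-A_Q)^{n_0}f$ belongs to $Y_0^{n_0}\Cs^\infty(M)$, and $\sigma(f-f_Q)\le2^{n_0}\sigma(A_Qf)$. By \eqref{eq:var} and \eqref{eq:fourth}, for large $T$ the function $I_Tf/\sqrt T$ is the sum of a term bounded in $L^4$ and a term whose $L^2$-norm is as small as we wish. For bounded $T$ it is uniformly bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
For $f\in\mathcal F$ with $\sigma(f)\le1$, let $W_f(x)=\ell^{-1/2}I_\ell f(xa_\ell^{-1})$. These functions are bounded in $L^2$. We first check that, uniformly in $f$ and $\ell\geq1$,
\begin{equation}\label{eq:Wholder}
\|W_f^g-W_f\|_2\ll\|g-e\|^{1/2}\qquad\text{for $g\in\SL(2,\R)$ near $e$.}
\end{equation}
For $g=u_t$, the difference comes from two orbit segments of length $|t|\ell$, and \eqref{eq:family} applies. For $g=b(q,s)$, put $x_0=xa_\ell^{-1}$, so that $xga_\ell^{-1}=x_0b(q,s/\ell)$. By \eqref{eq:comm},
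$$
\sqrt\ell\,W_f(xg)=\int_0^{\ell'}f_t(x_0u_t)\diff t,\qquad f_t=(1+q-st/\ell)^{-2}f^{b(q-st/\ell,\,s/\ell)},
$$
where $\ell'/\ell-1$ and $\|f_t-f\|_{\Cs^r}$ are $O(\|g-e\|)$. Again \eqref{eq:family} applies, and \eqref{eq:Wholder} follows.

Let $\chi$ be either $\min\{1,|\cdot|\}$ or $|\cdot|$. For $\|p\|=1$, consider
$$
J_T(\chi,p)(x)=\frac1T\int_0^T\chi\Big(\ell^{-1/2}I_\ell\big(p(t/T)\big)(xu_t)\Big)\diff t=\frac1T\int_0^T\chi\circ W_{p(t/T)}(xa_\ell u_{t/\ell})\diff t.
$$
The functions $\chi\circ W_f$ also satisfy \eqref{eq:Wholder}. By \eqref{eq:holder}, the variance of $J_T(\chi,p)$ is $O(T^{-\zeta\gamma})$, which is summable over powers of $2$. Therefore, for fixed $p$, the difference between $J_T(\chi,p)$ and its average tends to zero almost everywhere.

Apply this first with $\chi=|\cdot|$ and with $p$ constant, ranging over a basis of $\mathcal F$. It follows that, for almost every $x$ and all large $T$, the map $p\mapsto J_T(\min\{1,|\cdot|\},p)(x)$ is Lipschitz, with a constant independent of $x$ and $T$.

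From now on, $\chi=\min\{1,|\cdot|\}$. By \eqref{eq:var} and Lemma~\ref{lem:fourth}, the average of $\chi\circ W_f$ is bounded below, uniformly for $1/2\le\sigma(f)\le1$ and $\ell$ large. If $\|p\|=1$, then $\sigma(p(s))\geq1/2$ on a set of measure bounded below. So the average of $J_T(\chi,p)$ is at least some constant $4c>0$. Using a finite net in the sphere $\|p\|=1$, we conclude that, for almost every $x$ and all large $T$, we have $J_T(\chi,p)(x)\geq2c$ for all such $p$. The integrand is at most one, hence it is at least $c$ on a set of measure at least $cT$.
\end{proof}

\section{Shear of nearby orbits}\label{sec:shear}

In this section and the next, $h^\tau$ is a reduced time-change. Fix an $\mathfrak h$-invariant complement $\mathfrak r$ of $\mathfrak h\oplus\mathfrak k$ in $\mathfrak g$. Then $Y\mapsto\sigma(Y\tau)$ is a norm on $\mathfrak z\cap\mathfrak r$. Every point near $x\in M$ can be written uniquely as
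\begin{equation}\label{eq:coord}
x\exp(w)\,b(q,s)\,u_p\,k,\qquad\text{with $w\in\mathfrak r$ and $q,s,p\in\R$ small, and $k\in K$ near $e$.}
\end{equation}
The last two factors produce no divergence. We show that any displacement in the other directions produces a large drift along the flow, at a time when the two orbits are still close transversally.

\begin{proposition}\label{prop:shear}
Let $0<\kappa<1/100$. For almost every $x$ there is $c>0$ with the following property. Let $x'=x\exp(w)b(q,s)$, where $(w,q,s)\in\mathfrak r\times\R^2$ is small and non-zero. Then there are $T\geq1$, a measurable set $E\subset[0,T/c]$ with $|E|\geq cT$, and a measurable function $D\colon E\to\R$ with $cT^\kappa\le|D|\le T^{7\kappa}$, such that, as $(w,q,s)\to0$, we have $T\to\infty$ and
$$
\sup_{t\in E}\ \sup_{0\le r\le T^{1/4}}d\big(h^\tau_{t+r}(x'),\,h^\tau_{t+r+D(t)}(x)\big)\to0 .
$$
\end{proposition}

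\begin{proof}
Let $x$ satisfy Lemma~\ref{lem:upper} for $h_t$ with $\theta=1/2+\kappa$, and Proposition~\ref{prop:lower} with $\mathcal F=(\mathfrak z\cap\mathfrak r)\tau$ and $\zeta=6\kappa$. Implied constants may depend on $x$. Put
$$
w(t)=\Ad(u_{-t})w,\qquad q(t)=q-st,\qquad\varepsilon(T)=\max_{[0,T]}|w(t)|,\qquad\eta(T)=|q|+|s|T.
$$
Let $T\geq1$ be the least power of $2$ such that
\begin{equation}\label{eq:T}
\varepsilon(T)\geq T^{4\kappa-1/2}\qquad\text{or}\qquad\eta(T)\geq T^{6\kappa-1}.
\end{equation}
It exists because $(w,q,s)\neq0$, and it tends to infinity as $(w,q,s)\to0$. Since $w(t)$ is a polynomial of bounded degree, minimality gives
$$
\varepsilon:=\varepsilon(3T)\ll T^{4\kappa-1/2},\qquad\eta:=\eta(3T)\ll T^{6\kappa-1}.
$$

All times below lie in $[0,3T]$. By \eqref{eq:comm}, we have $x'u_{m(t)}=xu_tg_t$, where $g_t=\exp(w(t))b(q(t),s)$ is within $O(\varepsilon+\eta)$ of $e$. The difference between the clocks of the two orbits is
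\begin{equation}\label{eq:Delta}
\Delta(t)=\Theta(x',m(t))-\Theta(x,t)=\int_0^t\big(m'(r)\,\tau(xu_rg_r)-\tau(xu_r)\big)\diff r.
\end{equation}
By Taylor's formula, the integrand is the value at $xu_r$ of
$$
-2q(r)+w(r)\tau+\Big[\tfrac12w(r)^2\tau+2q(r)(X\tau-\tau+1)+sV\tau\Big]+O(\varepsilon^3+\varepsilon\eta+\eta^2).
$$
The remainder contributes $O(T^{12\kappa-1/2})$ to $\Delta$. For a fixed zero-average $f$, an interval $J\subset[0,3T]$ and a smooth function $\varphi$ on $J$, integration by parts gives
\begin{equation}\label{eq:parts}
\Big|\int_J\varphi(r)f(xu_r)\diff r\Big|\ll\Big(\sup_J|\varphi|+\int_J|\varphi'|\Big)T^{1/2+\kappa}.
\end{equation}
The square bracket is a combination of fixed zero-average functions with polynomial coefficients of size $O(\varepsilon^2+\eta)$, so it contributes $O(T^{9\kappa-1/2})$. Therefore
$$
\Delta(t)=P(t)+B(t)+o(1),\qquad P(t)=st^2-2qt,\qquad B(t)=\int_0^t(w(r)\tau)(xu_r)\diff r,
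$$
where $|P|\ll T^{6\kappa}$ and, by \eqref{eq:parts}, $|B|\ll T^{5\kappa}$.

We claim that $|\Delta|\gg T^\kappa$ on a subset $E_0\subset[0,2T]$ with $|E_0|\gg T$. If the second inequality in \eqref{eq:T} holds, then $|P|\gg T^{6\kappa}$ on half of $[0,T]$, and the claim follows.

Suppose that the first inequality holds, and let $\ell=T^{1-6\kappa}$. Let $Y(t)$ be the image of $w(t)$ under a fixed linear projection of $\mathfrak r$ onto $\mathfrak z\cap\mathfrak r$. Since $[U,w(t)]=-w'(t)=O(\varepsilon/T)$, we have $w(t)-Y(t)=O(\varepsilon/T)$. In particular, $\max_{[0,T]}|Y|\gg T^{4\kappa-1/2}$. On $[t,t+\ell]$, the function $r\mapsto w(r)-Y(t)$ has supremum and total variation $O(\varepsilon\ell/T)$. By \eqref{eq:parts},
$$
B(t+\ell)-B(t)=I_\ell\big(Y(t)\tau\big)(xu_t)+O(T^{-\kappa}),
$$
whereas $P(t+\ell)-P(t)=O(\eta\ell)=O(1)$. Proposition~\ref{prop:lower} now gives
$$
|\Delta(t+\ell)-\Delta(t)|\gg T^{4\kappa-1/2}\sqrt\ell=T^\kappa
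$$
for a positive proportion of $t\in[0,T]$. For each of these, $|\Delta|\gg T^\kappa$ either at $t$ or at $t+\ell$. This proves the claim.

Finally, we pass to the time of the flow $h^\tau$. The map $t\mapsto t^*=\Theta(x',m(t))$ is uniformly bi-Lipschitz, and
$$
h^\tau_{t^*}(x')=xu_tg_t=h^\tau_{t^*-\Delta(t)}(x)\,g_t.
$$
By \eqref{eq:Delta}, $|\Delta'|\ll\varepsilon+\eta$, so $\Delta$ varies by $o(1)$ on intervals of length $O(T^{1/4})$. We take $E=\{t^*:t\in E_0\}$ and $D(t^*)=-\Delta(t)$.
\end{proof}

\section{Joinings via shearing}\label{sec:fibres}

We now prove Theorem~\ref{thm:fibres}. We may assume that $S$ is a continuous flow on a compact metric space. By Egorov's Theorem, $\rho$ is carried by countably many compact sets $\Omega\subset\mathcal Y\times M$ on each of which the orbit averages converge to $\rho$ uniformly.

Let $\Omega_y=\{x:(y,x)\in\Omega\}$. We call $(y,x)\in\Omega$ an \emph{accumulation point} if $x$ is a limit of points of $\Omega_y$ whose coordinates \eqref{eq:coord} satisfy $(w,q,s)\neq0$. The accumulation points form a Borel set.

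\begin{lemma}\label{lem:bessel}
If the accumulation points of some $\Omega$ have positive measure, then $\rho=\nu\times\mu^\tau$.
\end{lemma}

\begin{proof}
We claim that, for every $j\geq1$, there is an ergodic invariant measure $\lambda_j$ on $\mathcal Y\times M^j$ under which each pair $(y,x_i)$ has law $\rho$, and each pair $(x_i,x_{i'})$, $i\neq i'$, has law $\mu^\tau\times\mu^\tau$. The claim implies the lemma. Indeed, if $F\in L^2(\nu)$ and $f\in L^2(\mu^\tau)$ has zero average, then
$$
j\int F(y)f(x)\diff\rho=\int F(y)\sum_{i=1}^jf(x_i)\diff\lambda_j=O\big(\sqrt j\,\|F\|_2\|f\|_2\big),
$$
so the integral on the left vanishes.

Apply Lemma~\ref{lem:upper} to $h^\tau$ and to $h^\tau\times h^\tau$, with common values $\theta<1$ and $r'$, and denote both functions by $R$. For smooth $F$ on $M\times M$, let $F_D(x,x')=F(x,h^\tau_Dx')$. The derivatives of $\Theta(x,t)$ and of $xu_t$ grow polynomially in $t$, and $\partial_t\Theta\geq\min\tau$. By implicit differentiation, there is $A$ such that $\|F_D\|_{\Cs^{r'}}\ll_F(1+|D|)^A$. We fix $0<\kappa<1/100$ with $(1+7A)\kappa<(1-\theta)/4$.

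We start from $\lambda_1=\rho$ and assume that $\lambda_j$ has been constructed. Choose a $\lambda_j$-generic point $(y,x_1,\dots,x_j)$ such that $(y,x_1)$ is an accumulation point of $\Omega$ and $x_1$ satisfies Proposition~\ref{prop:shear}. We also require that $x_1$ and the pairs $(x_i,x_1)$, $i\geq2$, satisfy the Ergodic Theorem for the sets $\{R>Q\}$, for all integers $Q$.

Take points of $\Omega_y$ converging to $x_1$, of the form $x'u_pk$ with $x'=x_1\exp(w)b(q,s)$ and $(w,q,s)\neq0$. Since $K$ commutes with $h^\tau$, the distance between $h^\tau_t(x'u_pk)$ and $h^\tau_t(x')$ tends to zero uniformly in $t$. Let $T,E,D$ be given by Proposition~\ref{prop:shear}. After removing from $E$ a set of measure $o(T)$, we have
$$
R(h^\tau_tx_1)\le T^\kappa\quad\text{and}\quad R(h^\tau_tx_i,h^\tau_tx_1)\le T^\kappa\qquad\text{for all $t\in E$ and $i\geq2$.}
$$
Flow the point $(y,x_1,\dots,x_j,x'u_pk)$ for time $t+r$, where $t$ is uniformly distributed in $E$ and $r$ is independent and uniformly distributed in $[0,T^{1/4}]$. Let $\lambda$ be a limit of the resulting laws on $\mathcal Y\times M^{j+1}$. It is an invariant measure, and we identify its marginals.

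The law of $t+r$ is bounded by a fixed multiple of the uniform law on $[0,T/c+T^{1/4}]$. Hence the marginal of $\lambda$ on $(y,x_1,\dots,x_j)$ is bounded by a multiple of $\lambda_j$, and by ergodicity it equals $\lambda_j$. In the same way, uniform convergence on $\Omega$ shows that $(y,x_{j+1})$ has law $\rho$.

Now let $1\le i\le j$, and let $F$ be smooth. By Proposition~\ref{prop:shear}, $\int F(x_i,x_{j+1})\diff\lambda$ is a limit of averages over $t\in E$ of
$$
T^{-1/4}\int_0^{T^{1/4}}F_{D(t)}\big(h^\tau_{t+r}x_i,\,h^\tau_{t+r}x_1\big)\diff r.
$$
We evaluate this by Lemma~\ref{lem:upper}, with error $O(T^{\kappa+7A\kappa-(1-\theta)/4})=o(1)$. For $i\geq2$, the main term is the average of $F_{D(t)}$ for $\mu^\tau\times\mu^\tau$, which equals the average of $F$. For $i=1$, it is $\int F(x,h^\tau_{D(t)}x)\diff\mu^\tau(x)$, which tends to the same value by mixing, because $|D(t)|\geq cT^\kappa$. So $(x_i,x_{j+1})$ has law $\mu^\tau\times\mu^\tau$.

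Since $\rho$ and $\mu^\tau\times\mu^\tau$ are ergodic, almost every ergodic component of $\lambda$ can serve as $\lambda_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibres}]
By Lemma~\ref{lem:bessel}, for almost every $(y,x)\in\Omega$, all points of $\Omega_y$ near $x$ have the form $xu_pk=h^\tau_{p'}(x)k$. Suppose that $p'\neq0$ for one of them. The homeomorphism $\Psi=h^\tau_{p'}(\cdot)k$ commutes with $h^\tau$, and $\mathrm{id}\times\Psi$ sends a $\rho$-generic point to another one. Hence $\mathrm{id}\times\Psi$ preserves $\rho$. But $\Psi$ is mixing, since $h^\tau$ is mixing and $K$ is compact, and this forces $\rho$ to be the product measure.

Thus a neighbourhood of $x$ in $\Omega_y$ is contained in $xK$. Almost every $(y,x)\in\Omega$ is such that $x$ lies in the support of $\rho_y|_{\Omega_y}$, so $\rho_y(xK)>0$ almost everywhere. This function of $(y,x)$ is invariant under the flow, hence constant.
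\end{proof}

\section{Renormalization of joinings}\label{sec:renorm}

Let $\rho$ be an ergodic joining of $h^{\tau_1}$ and $h^{\tau_2}$ other than the product, where $h^{\tau_2}$ is reduced. The symbols $G,M,Z,L,N,K$ refer to the second factor, and $\SL(2,\R)$ acts on both factors.

We fix a left-invariant Riemannian metric on $G$ which is also right $K$-invariant. We write $B_\delta$ for the $\delta$-ball around $e$, and $d_H$ for the Hausdorff distance on $M$. The union of the conjugates of $\Gamma\setminus\{e\}$ is closed, because $\Gamma$ is cocompact, and it does not meet $K$, because $\Gamma$ is torsion-free. Hence there is $\delta_0>0$ such that
\begin{equation}\label{eq:free}
\text{no element of $B_{\delta_0}K$ other than $e$ fixes a point of $M$.}
\end{equation}

Let $\psi(y)$ be the union of the $n$ orbits of $K$ given by Theorem~\ref{thm:fibres}. Define $\alpha(y,x,t)$ by $\Theta_2(x,\alpha)=\Theta_1(y,t)$. It is $K$-invariant in $x$, uniformly bi-Lipschitz in $t$, and an additive cocycle over the flow $(y,x)\mapsto(yu_t,xu_{\alpha(y,x,t)})$. By the invariance of $\rho$ and by Lemma~\ref{lem:upper}, there are $\theta<1$ and a finite function $R$ such that, for $y$ in an invariant set of full measure, all $x\in\psi(y)$ and all $t$,
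\begin{equation}\label{eq:psi}
\psi(yu_t)=\{x'u_{\alpha(y,x',t)}:x'\in\psi(y)\},\qquad|\alpha(y,x,t)-t|\le R(y)(1+|t|)^\theta.
\end{equation}
For $T\geq1$ we put $\psi_T(y)=\psi(ya_T^{-1})a_T$. Then $\psi_T$ satisfies \eqref{eq:psi} with
\begin{equation}\label{eq:psiT}
\alpha_T(y,x,t)=T^{-1}\alpha(ya_T^{-1},xa_T^{-1},Tt),\qquad R_T(y)=T^{\theta-1}R(ya_T^{-1}).
\end{equation}
The goal of this section is the following.

\begin{proposition}\label{prop:limit}
Along powers of $2$, the maps $\psi_T$ converge in measure to a map $\psi_\infty$, whose values are unions of at most $n$ orbits of $K$. For every $g\in\SL(2,\R)$ and almost every $y$, we have $\psi_\infty(yg)=\psi_\infty(y)g$ and $\psi(y)\subset\psi_\infty(y)N$.
\end{proposition}

\subsection{Orbits that are often close}

We begin with a version of the Basic Lemma of \cite{Ra86}; compare also \cite{AFR,Ta,LW}.

\begin{lemma}\label{lem:basic}
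Given $R_0\geq1$ and $\varepsilon>0$, the following holds for all sufficiently small $\delta$. Let $x,x'\in M$, let $E\subset[0,\infty)$ be measurable, and let $\varphi\colon E\to\R$ be a measurable function with
\begin{equation}\label{eq:phi}
|\varphi(t)-\varphi(t')-(t-t')|\le R_0(1+|t-t'|)^\theta\qquad\text{for all }t,t'\in E.
\end{equation}
Assume that $x'u_{\varphi(t)}=xu_tg_t$, with $g_t\in B_\delta K$, for all $t\in E$.
\begin{itemize}
\item[(a)] If $T$ is large and $|E\cap[0,T]|>\varepsilon T$, then there are $t\in E\cap[0,T]$ and $z\in L\cap B_{O(\delta)}K$ with $a_T^{-1}g_ta_T\in B_{o(1)}z$. The estimate as $T\to\infty$ is uniform in $x,x',E,\varphi$.
\item[(b)] If $E$ has lower density greater than $3\varepsilon$, then $g_t\in Z$ for some $t\in E$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t\in E$, the element $\hat g(t)=u_tg_tu_{-\varphi(t)}$ satisfies $x'=x\hat g(t)$. Let $E_t=\{t'\in E:\hat g(t')=\hat g(t)\}$. We fix a small $\zeta>0$, depending on $G$ and $\theta$, and we call $t$ \emph{$\ell$-heavy} if $|E_t\cap[t-\ell,t+\ell]|\geq\ell^{1-\zeta}$. Let $\mathfrak q$ be an $\mathfrak h$-invariant complement of $\mathfrak h\oplus\mathfrak l$, and write
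$$
g_t=\exp(w)\,b(q,s)\,u_p\,z,\qquad w\in\mathfrak q,\quad|w|+|q|+|s|+|p|\ll\delta,\quad z\in L\cap B_{O(\delta)}K .
$$
We again put $w(r)=\Ad(u_{-r})w$.

\emph{Step 1.} We show that, if $t$ is $\ell$-heavy, then
\begin{equation}\label{eq:heavy}
|w(r)|\ll\delta\ \text{ for }|r|\le\sqrt\ell,\qquad|\Ad(a_\ell^{-1})w|+|q|+|s|\ell\ll R_0\ell^{-\zeta}.
\end{equation}
In particular, $a_\ell^{-1}g_ta_\ell\in B_{O(R_0\ell^{-\zeta})}z$.

Let $J=(E_t-t)\cap[-\ell,\ell]$. By the Remez inequality, if a polynomial of bounded degree is bounded by $1$ on $J$, then its coefficient of degree $j$ is $O(\ell^{O(\zeta)-j})$. For $r\in J$ we have
\begin{equation}\label{eq:gtr}
g_{t+r}=\exp(w(r))\cdot u_{-r}\,b(q,s)\,u_{r+e(r)}\cdot z,\qquad\text{with }|e(r)|\ll R_0\ell^\theta.
\end{equation}
The vector $\xi=U\wedge X\wedge V\in\bigwedge^3\mathfrak g$ is fixed by $\SL(2,\R)$ and by $L$, and its stabilizer has Lie algebra $\mathfrak h\oplus\mathfrak l$. By \eqref{eq:gtr}, the polynomial
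$$
u_{-r}\exp(w)\xi-\xi=\exp(w(r))\xi-\xi
$$
is $O(\delta)$ on $J$ and at $0$. It is therefore $O(\delta)$ for $|r|\le\ell'$, where $\ell'=\ell^{1-O(\zeta)}$. The map $w\mapsto\exp(w)\xi$ is an immersion at $0\in\mathfrak q$, so by continuity $|w(r)|\ll\delta$ for $|r|\le\ell'$.

Each irreducible summand of $\mathfrak q$ has highest weight $j_1\geq1/2$. The component of $w$ of weight $j_1-j$ in it is $O((\ell')^{-j})$, and $\Ad(a_\ell^{-1})$ multiplies this component by $\ell^{j-j_1}$. Hence $|\Ad(a_\ell^{-1})w|\ll\ell^{O(\zeta)-1/2}$.

Next, the matrix $\exp(-w(r))=u_{-r}\exp(-w)u_r$ is a polynomial in $r$ which is bounded for $|r|\le\ell'$, so its norm is $O(\ell^{O(\zeta)})$ for $|r|\le\ell$. The same bound then holds on $J$ for the middle factor in \eqref{eq:gtr}. As a $2\times2$ matrix, this factor has first row
$$
\Big(1+q-sr,\ \ (1+q-sr)(r+e(r))-\frac r{1+q}\Big).
$$
It follows that $\big(1+q-(1+q)^{-1}\big)r-sr^2=O(R_0\ell^{\theta+O(\zeta)})$ on $J$, whence $|q|+|s|\ell\ll R_0\ell^{\theta-1+O(\zeta)}$. For small $\zeta$, this proves \eqref{eq:heavy}.

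\emph{Step 2.} Fix a small $\delta_1>0$, and call $t$ \emph{$\ell$-close} if $a_\ell^{-1}g_ta_\ell\in B_{\delta_1}K$. Suppose that $t,t'$ are $\ell$-close and $|t-t'|\le\ell$. The element
$$
u_{-t}\,\hat g(t')\hat g(t)^{-1}u_t=u_{t'-t}\,g_{t'}\,u_{\varphi(t)-\varphi(t')}\,g_t^{-1}
$$
fixes $xu_t$. Its conjugate by $a_\ell$ fixes $xu_ta_\ell$ and, by \eqref{eq:phi}, lies in $B_{O(\delta_1+R_0\ell^{\theta-1})}K$. If $\ell$ is at least some $\ell_0$, then \eqref{eq:free} gives $\hat g(t)=\hat g(t')$.

We take $\ell_0$ large in terms of $R_0$ and $\varepsilon$. We then take $\delta$ so small that every $t\in E$ is $\ell$-close for $1\le\ell\le2\ell_0$, and that $\ell$-heavy implies $\ell$-close for $\ell\geq\ell_0$.

\emph{Step 3.} Let $T\geq2\ell_0$, and consider the scales $\ell=2^{-j}T\geq\ell_0$, $j\geq0$. Assign to each $t\in E\cap[0,T]$ the largest scale at which it is heavy, or the smallest scale if there is none. A point of scale $\ell<T$ is $\ell$-close and not $2\ell$-heavy. By Step 2, the points of scale $\ell$ in an interval of length $\ell$ belong to a single class $E_t$, so their measure is at most $(2\ell)^{1-\zeta}$. Summing over intervals and scales, the points of scale less than $T$ have measure $O(\ell_0^{-\zeta}T)$, which is at most $\varepsilon T$. All the remaining points are $T$-heavy and belong to a single class. Together with Step 1, this proves (a).

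Under the assumption of (b), that class has measure greater than $2\varepsilon T$ in $[0,T]$ when $T$ is large, so it coincides with the class obtained for $2T$. Any fixed $t$ in it is then $\ell$-heavy for arbitrarily large $\ell$. By \eqref{eq:heavy}, we have $q=s=0$, and the polynomial $w(r)$ is bounded, hence constant. Thus $g_t\in Z$.
\end{proof}

We will apply the lemma to pairs $xu_{\varphi_1(t)}$, $x'u_{\varphi_2(t)}$, where both $\varphi_i$ satisfy \eqref{eq:phi} and $\varphi_1$ is uniformly bi-Lipschitz and increasing, with $\varphi_1(0)=0$. For this it suffices to use $\varphi_1(t)$ as the new variable, which changes $R_0$, $T$ and the density of $E$ by bounded factors.

\subsection{Convergence of the renormalized maps}

\begin{lemma}[Asymptotic equivariance]\label{lem:equiv}
For every $g\in\SL(2,\R)$, the distance $d_H\big(\psi_T(yg),\psi_T(y)g\big)$ tends to zero in measure as $T\to\infty$. In particular, so does $d_H(\psi_{2T}(y),\psi_T(y))$.
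\end{lemma}

\begin{proof}
The second claim follows from the first, because $\psi_{2T}(y)=\psi_T(ya_2^{-1})a_2$. The elements $g$ satisfying the first claim form a group, which contains $\bU$ by \eqref{eq:psiT}. It therefore suffices to show, for every $s\neq0$, that with high probability every point of $\psi_T(y)v_s$ is close to $\psi_T(yv_s)$; the reverse inclusion follows by using $-s$.

Put $y_0=ya_T^{-1}$ and $y_1=y_0v_{s/T}$. Given $x\in\psi(y_0)$, we look for $x_1\in\psi(y_1)$ such that $xa_Tv_s$ is close to $x_1a_TK$.

Fix a compact set $\Omega\subset M_1$ of measure greater than $9/10$ on which \eqref{eq:psi} holds, $\psi$ is continuous and $R$ is bounded. Let $\delta>0$ be small, and let $m(t)=t/(1-st/T)$. By \eqref{eq:comm},
$$
y_1u_{m(t)}=y_0u_t\,b(-st/T,s/T).
$$
Choose $\eta>0$ small in terms of $s$ and $\delta$. If $T$ is large, $t\in[0,\eta T]$, and both $y_0u_t$ and $y_1u_{m(t)}$ lie in $\Omega$, then their images under $\psi$ are $\delta$-close. By the Ergodic Theorem, outside a set of $y$ of measure $o(1)$, this happens for at least half of the times $t\in[0,\eta T]$. Since $\psi(y_1)$ consists of $n$ orbits of $K$, there are $x_1\in\psi(y_1)$ and a set $E$ of such times, with $|E|\geq\eta T/2n$, on which
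$$
x_1u_{\alpha(y_1,x_1,m(t))}\in xu_{\varphi_1(t)}B_\delta K,\qquad\text{where }\varphi_1(t)=\alpha(y_0,x,t).
$$
Let $x'=x_1v_{-s/T}$ and $\varphi_2(t)=m^{-1}\big(\alpha(y_1,x_1,m(t))\big)$. Using \eqref{eq:comm} again, we get $x'u_{\varphi_2(t)}\in xu_{\varphi_1(t)}B_{2\delta}K$ for $t\in E$.

By \eqref{eq:psi} and the cocycle identity, $\varphi_1$ satisfies \eqref{eq:phi} on $E$, and $\varphi_1(t)=t+O(T^\theta)$ there. For the same reason, $e(t)=\alpha(y_1,x_1,m(t))-m(t)$ satisfies $|e(t)|\ll(\eta T)^\theta$ and $|e(t)-e(t')|\ll(1+|t-t'|)^\theta$ on $E$. Now
$$
\varphi_2(t)-t=\int_0^{e(t)}(m^{-1})'(m(t)+r)\diff r,
$$
where $(m^{-1})'=O(1)$ and $(m^{-1})''=O(1/(\eta T))$. So $\varphi_2$ has the same two properties as $\varphi_1$, and the constant in \eqref{eq:phi} does not depend on $\delta$, $\eta$ or $T$.

We apply Lemma~\ref{lem:basic}(a) at a scale proportional to $\eta T$, and conjugate by a fixed diagonal element to pass to the scale $T$. We find $t\in E$ and $z\in L\cap B_{O(\delta)}K$ with
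$$
x'a_T\,u_{\varphi_2(t)/T}\in xa_T\,u_{\varphi_1(t)/T}\,B_{o(1)}z.
$$
The numbers $\varphi_i(t)/T$ are bounded and differ by $o(1)$, and $z$ commutes with $\SL(2,\R)$. Hence $x_1a_T=x'a_Tv_s\in xa_Tv_sB_{O(\delta)+o(1)}K$. As $\delta$ is arbitrarily small, the proof is complete.
\end{proof}

From now on, $T$ and $T'$ range over $\{1,2,4,\dots\}$.

\begin{lemma}\label{lem:link}
For every $\varepsilon>0$ there is $\delta>0$ such that, for all $T,T'$, every $y$ outside a set of measure $\varepsilon$ has the following property: if $g\in B_\delta$ and $\psi_T(y)g$ meets $\psi_{T'}(y)$, then $g\in NK$.
\end{lemma}

\begin{proof}
We first prove the statement with $Z$ in place of $NK$. Consider the space of triples $(y,xK,x'K)$, with $x\in\psi_T(y)$ and $x'\in\psi_{T'}(y)$, endowed with $\mu_1$ on the base and the uniform measure on the $n^2$ points of each fibre. By \eqref{eq:psi}, the cocycles $\alpha_T$ and $\alpha_{T'}$ define a measure-preserving flow on it. Fix a large $R_0$, and consider the triples with $R_T(y),R_{T'}(y)\le R_0$ and $x'\in x(B_\delta K\setminus Z)$. By Lemma~\ref{lem:basic}(b), every orbit visits this set with arbitrarily small lower density, provided that $\delta$ is small. By the Ergodic Theorem, its measure is then arbitrarily small, uniformly in $T$ and $T'$. This proves our first claim.

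Let $z\mapsto\bar z$ be the projection $Z\to L$ with kernel $N$. It is invariant under conjugation by $a_T$, and it remains to show that $\bar g\in K$. For $j=1,2$, let
$$
\mathcal S_j(y)=\{\bar z:z\in Z,\ \psi_1(y)z\cap\psi_j(y)\neq\emptyset\}.
$$
For almost every $y$, the points of $\psi_1(y)$ have trivial stabilizer in $Z$, so $\mathcal S_j(y)$ is a finite union of double cosets of $K$. Hence, outside a set of small measure, all elements of $\mathcal S_j(y)$ in a small fixed neighbourhood of $e$ belong to $K$. The analogous set for the pair $(\psi_T,\psi_{jT})$ is $\mathcal S_j(ya_T^{-1})$. This proves the lemma when $T'=T$ or $T'=2T$.

Together with Lemma~\ref{lem:equiv}, this case shows that $\psi_{2T}(y)N=\psi_T(y)N$ with probability tending to one. That probability does not depend on $T$, so $\psi_T(y)N$ is almost surely independent of $T$.

Now let $T,T'$ be arbitrary, and suppose that $g\in Z\cap B_\delta$ and that $\psi_T(y)g$ meets $\psi_{T'}(y)$. Then $\psi_T(y)gN$ meets $\psi_T(y)$, so $\bar g\in\mathcal S_1(ya_T^{-1})\cap B_{O(\delta)}$. Outside a set of small measure, this gives $\bar g\in K$.
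\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Let $\varepsilon>0$ be small, and let $\delta\le\varepsilon$ be given by Lemma~\ref{lem:link}. Let $\Lambda\geq1$ bound the norms of $\Ad(u_2^{\pm1})$ and $\Ad(v_2^{\pm1})$, and put $\delta_1=\delta/(2\Lambda)$ and $\delta_2=\delta_1/(2\Lambda)$.

If $g\in NK$ and $v_2^{-1}gv_2\in Z$, then $g$ commutes with both $\bU$ and $v_2\bU v_2^{-1}$, so $g\in L\cap NK=K$. By compactness, there is $\delta_3\in(0,\delta_1/4)$ such that
\begin{equation}\label{eq:gap}
g\in NK\cap\overline{B_{\delta_1}}\quad\text{and}\quad v_2^{-1}gv_2\in B_{\delta_3}ZB_{\delta_3}\qquad\Longrightarrow\qquad g\in B_{\delta_2}K.
\end{equation}
Choose $T_*$ such that, for $T\geq T_*$, the distances in Lemma~\ref{lem:equiv} for $g=u_2$ and $g=v_2$, and the distance $d_H(\psi_{2T},\psi_T)$, are less than $\delta_3$ outside a set of measure $\varepsilon$. For $T,T'\geq T_*$, define
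$$
F(y)=d_H(\psi_T(y),\psi_{T'}(y)),\qquad A_{T,T'}=\{F\le\delta_1\}.
$$

We claim that $F\le\delta_2$ on $A_{T,T'}$, outside a set of measure $O(\varepsilon)$. Let $y\in A_{T,T'}$ be such that Lemma~\ref{lem:link} applies at $y$ and at $yv_2$, and such that $\psi_T$ and $\psi_{T'}$ are $v_2$-equivariant at $y$ up to $\delta_3$. Given $x\in\psi_T(y)$, take $g\in\overline{B_{\delta_1}}$ with $xg\in\psi_{T'}(y)$. Then $g\in NK$. There are $g_1,g_2\in B_{\delta_3}$ with $xv_2g_1\in\psi_T(yv_2)$ and $xgv_2g_2\in\psi_{T'}(yv_2)$. These two points differ by $g_1^{-1}v_2^{-1}gv_2g_2\in B_\delta$, which must therefore belong to $Z$. By \eqref{eq:gap}, the point $x$ is within $\delta_2$ of $\psi_{T'}(y)$. Exchanging $T$ and $T'$ proves the claim.

Since $\Lambda\delta_2+2\delta_3\le\delta_1$, the claim shows that $u_2$ and $v_2$ map $A_{T,T'}$ into itself up to measure $O(\varepsilon)$. It also shows that $A_{T,T'}\subset A_{T,2T'}$ up to measure $O(\varepsilon)$. Using \eqref{eq:expand} on $M_1$, we obtain
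$$
\mu_1(A_{T,T'})\big(1-\mu_1(A_{T,T'})\big)\ll\varepsilon,\qquad\mu_1(A_{T,2T'})\geq\mu_1(A_{T,T'})-O(\varepsilon).
$$
By the first inequality, each of these measures is within $O(\varepsilon)$ of $0$ or of $1$. By the second, it cannot drop from near $1$ to near $0$ when $T'$ doubles. Since $\mu_1(A_{T,T})=1$, we conclude that $\mu_1(A_{T,T'})\geq1-O(\varepsilon)$ for all $T'\geq T\geq T_*$.

Thus $\psi_T$ is a Cauchy sequence in measure. Its limit $\psi_\infty$ takes values in unions of at most $n$ orbits of $K$, and it is equivariant by Lemma~\ref{lem:equiv}.

Finally, fix $T\geq T_*$. For every $T'\geq T$, we have $\psi_T(y)\subset\psi_{T'}(y)(NK\cap\overline{B_\delta})$ with probability $1-O(\varepsilon)$. Let $T'\to\infty$ along a subsequence converging almost everywhere. By Fatou's Lemma, $\psi_T(y)\subset\psi_\infty(y)N$ with probability $1-O(\varepsilon)$. By the equivariance of $\psi_\infty$ under $a_T$, this is also the probability that $\psi(y)\subset\psi_\infty(y)N$, and $\varepsilon$ is arbitrary.
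\end{proof}

\section{Proof of the main result}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\rho$ be an ergodic joining other than the product. We first locate its support up to displacements along the orbits.

\begin{lemma}\label{lem:support}
There is a correspondence $M'$ such that $M'(\bU_1\times\bU_2)$ has full $\rho$-measure.
\end{lemma}

\begin{proof}
The statement is unaffected if we replace each $\tau_i$ by a cohomologous generator, because the resulting isomorphisms preserve each orbit. It is also symmetric in the two factors. By Lemma~\ref{lem:reduce}, we may therefore assume either that $\tau_1=\tau_2=1$ or that $h^{\tau_2}$ is reduced. In the first case, we apply (R) to a generic point.

In the second case we use Proposition~\ref{prop:limit}. Let $\Omega\subset M_1$ be a compact set of positive measure on which $\psi_\infty$ is continuous. The set $\{(y,x):y\in\Omega,\ x\in\psi_\infty(y)\}$ is compact and has zero measure for $\mu_1\times\mu_2$. For $\rho$-almost every $(y,x)$ there is $z\in N$ with $xz\in\psi_\infty(y)$, and the orbit $(yu_t,xzu_t)$ spends a positive proportion of time in that set. So it does not equidistribute towards $\mu_1\times\mu_2$, and neither does its translate $(yu_t,xu_t)$. By (R), almost every $(y,x)$ lies in a correspondence.

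There are only countably many correspondences up to translation by $\{e\}\times Z$. Indeed, each one has the form $(\Gamma_1\times\Gamma_2)G'(e,g)$, where the Lie algebra of $G'$ is a graph and $G'\cap(\Gamma_1\times\Gamma_2)$ is a cocompact lattice in $G'$. This lattice is finitely generated, and it determines $G'$ by the Borel Density Theorem. Given $G'$, the requirement that $U_1$ be sent to $U_2$ determines the coset $gZ$.

By ergodicity, one of the invariant sets $M'(\{e\}\times Z)$ has full measure. For almost every $(y,x)$, the set $\{z\in Z:(y,xz)\in M'\}$ is non-empty and finite, since $M'\to M_1$ is a finite cover and $x$ has trivial stabilizer in $Z$. Its image in $Z/\bU_2$ is invariant under the flow, hence constant. Translating $M'$ by a suitable element of $\{e\}\times Z$ gives the result.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:support}, almost every $(y,x)$ can be written with $x=h^{\tau_2}_{\tilde w}(x_0)$, where $(y,x_0)\in M'$ and $\tilde w\in\R$. This representation is unique. Indeed, for almost every $y$, all points of $M'$ above $y$ have dense orbits in $M'$. If two of them differed by $(e,u_p)$, with $p\neq0$, then $(e,u_p)$ would preserve $M'$ and permute the finite fibre above $y$. A power of $u_p$ would then fix $x$, which has trivial stabilizer.

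The map $(y,x)\mapsto(y,x_0)$ intertwines $h^{\tau_1}\times h^{\tau_2}$ with the time-change of the unipotent flow on $M'$ generated by $\tau_1(y)$. The image of $\rho$ is invariant, and it is absolutely continuous because it projects to $\mu_1^{\tau_1}$ under a finite cover. By ergodicity, it equals $\tau_1\diff\mu'$.

When $(y,x_0)$ moves to $(yu_t,x_0u_t)$, the function $\tilde w$ increases by $\Theta_1(y,t)-\Theta_2(x_0,t)$. The conditional law of $\tilde w$ given $(y,x_0)$ is translated by the same amount, so its least median $w(y,x_0)$ satisfies \eqref{eq:cohom}. The difference $\tilde w-w$ is invariant, hence constant, and we absorb this constant into $w$. Thus $\rho$ is algebraic.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:disj}}

If two admissible time-changes are not disjoint, then they have an ergodic joining other than the product, and Theorem~\ref{thm:main} provides $M'$ and $w$ satisfying \eqref{eq:cohom}. Hence
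$$
T^{-1/2}\big(I_T(\tau_1-1)(y)-I_T(\tau_2-1)(x)\big)\to0
$$
in $\mu'$-measure. By Lemma~\ref{lem:fourth}, the convergence holds in $L^2(\mu')$, and \eqref{eq:var} gives $\sigma(\tau_1)=\sigma(\tau_2)$.

If $\tau$ is not cohomologous to $1$, then $\sigma(\tau)>0$ by Lemma~\ref{lem:reduce}. The flow $\{h^\tau_{pt}\}_{t\in\R}$ is the time-change, with generator $\tau$, of the unipotent flow of $pU$. It is admissible, and replacing $U$ by $pU$ divides $\sigma(\tau)^2$ by $p$. The second claim therefore follows from the first. \qed

\begin{thebibliography}{99}

\bibitem{AFR} M.~Artigiani, L.~Flaminio, D.~Ravotti, \emph{On rigidity properties of time-changes of unipotent flows}, arXiv:2209.01253.

\bibitem{BEG} M.~Bj\"orklund, M.~Einsiedler, A.~Gorodnik, \emph{Quantitative multiple mixing}, J. Eur. Math. Soc. 22 (2020).

\bibitem{CM} D.~Collingwood, W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

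\bibitem{CHH} M.~Cowling, U.~Haagerup, R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem{DKW} C.~Dong, A.~Kanigowski, D.~Wei, \emph{Rigidity of joinings for some measure preserving systems}, arXiv:1812.05483.

\bibitem{FF} L.~Flaminio, G.~Forni, \emph{Orthogonal powers and M\"obius conjecture for smooth time changes of horocycle flows}, Electron. Res. Announc. Math. Sci. 26 (2019).

\bibitem{FU} G.~Forni, C.~Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. 6 (2012).

\bibitem{KL} A.~Kanigowski, M.~Lema\'nczyk, \emph{Spectral theory of dynamical systems}, arXiv:2006.11616.

\bibitem{KLU} A.~Kanigowski, M.~Lema\'nczyk, C.~Ulcigrai, \emph{On disjointness properties of some parabolic flows}, Invent. Math. 221 (2020).

\bibitem{LW} E.~Lindenstrauss, D.~Wei, \emph{Time change rigidity for unipotent flows}, arXiv:2502.08081.

\bibitem{Ma} B.~Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. 105 (1977).

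\bibitem{NW} H.-H.~Nguyen, D.~Wei, \emph{Rigidity of time changes of $\mathfrak{sl}_2$-induced unipotent flows on finite volume quotients}, arXiv:2611.15182.

\bibitem{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem{Ra83} M.~Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem{Ra86} M.~Ratner, \emph{Rigidity of time changes for horocycle flows}, Acta Math. 156 (1986).

\bibitem{Ra87} M.~Ratner, \emph{Rigid reparametrizations and cohomology for horocycle flows}, Invent. Math. 88 (1987).

\bibitem{Ra87b} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem{Ra90} M.~Ratner, \emph{On measure rigidity of unipotent subgroups of semisimple groups}, Acta Math. 165 (1990).

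\bibitem{Ra91} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem{Rav} D.~Ravotti, \emph{Polynomial mixing for time-changes of unipotent flows}, arXiv preprint (2020).

\bibitem{Rav25} D.~Ravotti, \emph{Mixing asymptotics for time-changes of horocycle flows}, arXiv:2512.01488.

\bibitem{Si} L.~D.~Simonelli, \emph{Absolutely continuous spectrum for parabolic flows/maps}, Discrete Contin. Dyn. Syst. 38 (2018).

\bibitem{Ta} S.~Tang, \emph{Rigidity of joinings for time-changes of unipotent flows on quotients of Lorentz groups}, arXiv:2107.03295.

\end{thebibliography}

\end{document}
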